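\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmAlfa}{Theorem}
\renewcommand{\thethmAlfa}{\Alph{thmAlfa}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\hB}{\widehat{\mathcal B}}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\sP}{\mathsf P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
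\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[Repeated averages and embeddings into reflexive spaces]{Repeated averages and coarse embeddings into reflexive Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 46B80. Secondary: 46B10, 46B20, 46B85}
\keywords{Coarse and uniform embeddings, reflexivity, weak sequential completeness, property $\mathcal Q$, repeated averages}

\begin{abstract}
We prove that a Banach space which coarsely embeds into a reflexive space, or whose unit ball uniformly embeds into one, is weakly sequentially complete. Such a space is therefore reflexive or contains $\ell_1$. The proof rests on a transfinite version of Kalton's property $\mathcal Q$, in which sets of a fixed size are replaced by repeated averages. This invariant characterizes reflexivity among the spaces not containing $\ell_1$. Finally, we show that property $\mathcal Q$ itself does not imply embeddability into a reflexive space, even for quasi-reflexive spaces or for Schur spaces.
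\end{abstract}

\maketitle

\section{Introduction}

Reflexivity is not determined by the uniform structure of a Banach space: Ribe \cite{Ribe} found a reflexive space that is uniformly homeomorphic to a space containing $\ell_1$. On the other hand, Kalton \cite{Kalton2007} proved that $c_0$ embeds neither coarsely nor uniformly into a reflexive space. His obstruction, property $\cQ$, is a concentration inequality for Lipschitz maps on the interlacing graphs. He also showed that a space with property $\cQ$ and without $\ell_1$ spreading models is reflexive. Two questions go back to that work (see \cite{Kalton2008} and \cite{BL} for background).
\begin{enumerate}[(1)]
\item If $X$ coarsely embeds into a reflexive space, or if its unit ball uniformly embeds into one, must $X$ be weakly sequentially complete?
\item Does every separable space with property $\cQ$ admit such embeddings?
\end{enumerate}
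We answer the first question positively and the second negatively. To our knowledge, Kalton's theorem was the best general result towards (1). The conclusion of (1) was also known for stable Banach spaces \cite{GL}. Among recent related results, Su\'arez \cite{Suarez} has built $\mathcal L_\infty$-spaces with property $\cQ$, and Sari \cite{Sari} has shown that $c_0$ coarse Lipschitz embeds into a separable dual. So the target in (1) cannot be an arbitrary separable dual.

Our starting point is an idea of Causey and Lancien \cite[Section 7]{CL}. To tell apart spaces that behave alike in all asymptotic games of a prescribed length, they let the moves themselves determine the length of the game, through a Schreier family, and they weight the moves by repeated averages. Property $\cQ$ also involves only sets of a prescribed size, and we modify it in the same way. In Section \ref{properties}, we define interlacing for two weighted sets, which may have very different sizes: each new integer goes to the set that has collected less mass so far. This yields a coarse and uniform invariant, which we call $\cQ_{\omega_1}$. Metric spaces indexed by Schreier families appear in \cite{BLMS} and in the work of Motakis and Schlumprecht \cite{MS}, who characterize reflexivity by comparing a map with two different metrics built from repeated averages.

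In Section \ref{tools}, we show that reflexive spaces have $\cQ_{\omega_1}$ and we construct the averages that will be needed. In Section \ref{wsc}, we prove that two interlaced averages of a weakly Cauchy sequence can be made close in norm, even when this sequence has an $\ell_1$ spreading model. For a bounded sequence $(x_n)$ in $X$, put
\[
\osc(x_n)=\sup_{x^*\in B_{X^*}}\ \limsup_{m,n\to\infty}|x^*(x_m-x_n)|.
\]
Our main result gives weak sequential completeness in the quantitative form studied in \cite{KPS}.

\begin{thmAlfa}\label{A}
Let $X$ be a Banach space. Assume that $X$ coarsely embeds into a reflexive space, or that $B_X$ uniformly embeds into a reflexive space. Then $X$ is weakly sequentially complete. More precisely, there is a constant $C$ such that
\[
\dist(x^{**},X)\leqslant C\osc(x_n)
\]
for every bounded sequence $(x_n)$ in $X$ and every weak$^*$ cluster point $x^{**}\in X^{**}$ of $(x_n)$.
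\end{thmAlfa}

In particular, the presence of $\ell_1$ in Ribe's example cannot be avoided, and we obtain a metric characterization of reflexivity.

\begin{thmAlfa}\label{B}
For a Banach space $X$ not containing $\ell_1$, the following are equivalent.
\begin{enumerate}[(i)]
\item $X$ is reflexive.
\item $X$ coarsely embeds into a reflexive space.
\item $B_X$ uniformly embeds into a reflexive space.
\item $X$ has $\cQ_{\omega_1}$.
\end{enumerate}
\end{thmAlfa}

In Section \ref{optimal}, we turn to question (2).

\begin{thmAlfa}\label{C}
There are separable Banach spaces $X$ and $V$ with property $\cQ$ such that $\dim X^{**}/X=1$ and $V$ has the Schur property, and such that neither space coarsely embeds into a reflexive space and neither unit ball uniformly embeds into a reflexive space.
\end{thmAlfa}

We believe that the existence of a non-reflexive, quasi-reflexive space with property $\cQ$ was already known to Kalton, and we claim no priority for that part. We give a complete construction, which shows in addition that no countable set of our inequalities can replace $\cQ_{\omega_1}$ in Theorem \ref{B}.

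\section{The properties and their invariance}\label{properties}

Banach spaces are real, and $B_X$ is the closed unit ball of $X$. For a map $\phi$ between metric spaces, let
\begin{align*}
\omega_\phi(t)&=\sup\{d(\phi(x),\phi(y)): d(x,y)\leqslant t\},\\
\rho_\phi(t)&=\inf\{d(\phi(x),\phi(y)): d(x,y)\geqslant t\}.
\end{align*}
Then $\phi$ is a \emph{coarse embedding} if $\omega_\phi$ is finite and $\lim_{t\to\infty}\rho_\phi(t)=\infty$. It is a \emph{uniform embedding} if $\lim_{t\to0}\omega_\phi(t)=0$ and $\rho_\phi(t)>0$ for all $t>0$.

Subsets of $\N=\{1,2,\ldots\}$ are identified with increasing sequences. We write $F<G$ if all elements of $F$ are smaller than all elements of $G$, and $s\smallfrown n=s\cup\{n\}$ when $s<\{n\}$. The letter $M$ always stands for an infinite subset of $\N$.

A \emph{front} is a family $\cB$ of non-empty finite subsets of $\N$ such that every infinite subset of $\N$ has exactly one initial segment in $\cB$. We let $\cB|M=\{F\in\cB:F\subset M\}$, and we denote by $\hB$ the tree of all initial segments of members of $\cB$, including $\varnothing$. It follows from the definition that $\hB$ is well-founded, that $\cB$ is its set of terminal nodes, and that $s\smallfrown n\in\hB$ whenever $s\in\hB\setminus\cB$ and $s<\{n\}$. We will use the theorem of Nash-Williams \cite{NW}: if $\cB|M$ is split into two classes, there is an infinite $M'\subset M$ such that $\cB|M'$ lies in one of them.

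\begin{definition}
A \emph{scheme} is a pair $\sP=(\cB,\mu)$, where $\cB$ is a front and $\mu:\hB\to[0,1]$ is strictly increasing along branches, with $\mu(\varnothing)=0$ and $\mu=1$ on $\cB$. Each $F\in\cB$ carries the probability measure $\PP_F$ given by
\[
\PP_F(n)=\mu(F\cap[1,n])-\mu(F\cap[1,n)),\qquad n\in F.
\]
\end{definition}

Equivalently, a scheme assigns to each $F\in\cB$ a probability measure with support $F$, in such a way that the weight of $n\in F$ depends only on $F\cap[1,n]$. This is a variant of the probability blocks of \cite{CN}. The simplest example, denoted $\mathsf K_k$, is the family $[\N]^k$ of all sets of size $k$, with uniform weights. The maximal sets of a Schreier family, with the repeated averages used in \cite{CL}, form another one.

Fix a scheme $\sP$ and a set $M$. We deal the elements of $M$, in increasing order, into two sets $s$ and $t$, both initially empty. The next integer is added to $s$ if $\mu(s)\leqslant\mu(t)$ and to $t$ otherwise, and we stop as soon as $\mu(s)=\mu(t)=1$. The set that receives an integer has mass less than $1$, so both sets remain in $\hB$. Since $\hB$ is well-founded, the procedure ends with two disjoint sets $F,G\in\cB|M$. A pair $(F,G)$ obtained in this way from some $M$ is called \emph{interlaced}. For $\mathsf K_k$, these are the pairs $(\{n_i\},\{m_i\})$ with $n_1<m_1<\cdots<n_k<m_k$.

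For a map $f$ from $\cB$ into a Banach space, we put
\begin{align*}
\Lip_\sP(f)&=\sup\{\|f(F)-f(G)\|:(F,G)\text{ interlaced}\},\\
\Delta(f)&=\inf_M\ \diam f(\cB|M).
\end{align*}

\begin{definition}
A Banach space $X$ has $\cQ(\sP,C)$ if $\Delta(f)\leqslant C\Lip_\sP(f)$ for every bounded $f:\cB\to X$. It has $\cQ_{\omega_1}$ if there is $C>0$ such that it has $\cQ(\sP,C)$ for every scheme $\sP$.
\end{definition}

Kalton's interlacing graph on $[\N]^k$ joins two distinct sets when $n_1\leqslant m_1\leqslant\cdots\leqslant n_k\leqslant m_k$. It has finite diameter. The space $X$ has \emph{property $\cQ$} if there is $C$ such that $\Delta(f)\leqslant C\Lip(f)$ for all $k$ and all Lipschitz maps $f$ from this graph into $X$. Thus a space that has $\cQ(\mathsf K_k,C)$ for all $k$ has property $\cQ$. All these properties pass to subspaces.

\begin{proposition}\label{invariance}
Assume that $Y$ has $\cQ_{\omega_1}$. If $X$ coarsely embeds into $Y$, or if $B_X$ uniformly embeds into $Y$, then $X$ has $\cQ_{\omega_1}$.
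\end{proposition}

\begin{proof}
Let $C$ be a constant for $Y$, let $\sP=(\cB,\mu)$ be a scheme and let $f:\cB\to X$ be bounded.

If $\phi:X\to Y$ is a coarse embedding, choose $t>0$ with $\rho_\phi(t)>C\omega_\phi(1)$. The map $\phi\circ f$ is bounded. If we had $\Lip_\sP(f)\leqslant1$ and $\Delta(f)>t$, we would get $\rho_\phi(t)\leqslant\Delta(\phi\circ f)\leqslant C\omega_\phi(1)$. By homogeneity, $X$ has $\cQ(\sP,t)$.

If $\phi:B_X\to Y$ is a uniform embedding, then $\phi$ is bounded. Choose $t>0$ with $C\omega_\phi(t)<\rho_\phi(\frac13)$. It is enough to show that $\Delta(f)=\frac12$ implies $\Lip_\sP(f)>t$. Pick $M$ with $\diam f(\cB|M)\leqslant1$. Restricting $\sP$ and $f$ to the subsets of $M$, and identifying $M$ with $\N$ by its increasing enumeration, we obtain a scheme $\sP'$ and a map $f'$ with $\Delta(f')\geqslant\frac12$ and $\Lip_{\sP'}(f')\leqslant\Lip_\sP(f)$. After a translation, $f'$ takes its values in $B_X$. Hence
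\[
\rho_\phi(\tfrac13)\leqslant\Delta(\phi\circ f')\leqslant C\omega_\phi(\Lip_\sP(f)),
\]
and $\Lip_\sP(f)>t$.
\end{proof}

\section{First tools}\label{tools}

\subsection{A selection game}
We fix a free ultrafilter $\cU$ on $\N$ for the rest of the paper. Consider the game in which, at round $i$, Player I chooses $U_i\in\cU$ and Player II chooses $m_i\in U_i$, larger than all the previous $m_l$. We say that a statement holds \emph{for generic $M$} if Player I has a strategy which forces $M=\{m_1,m_2,\ldots\}$ to satisfy it. If finitely many statements hold for generic $M$, then so does their conjunction, since Player I may intersect the sets given by the various strategies.

Let $\cB$ be a front. A map $h$ from $\hB$ into a Hausdorff space is \emph{harmonic} if
\[
h(s)=\lim_{n,\cU}h(s\smallfrown n)\qquad\text{for all }s\in\hB\setminus\cB.
\]
By well-founded recursion, every map from $\cB$ into a compact Hausdorff space has a harmonic extension to $\hB$.

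\begin{lemma}\label{kernel}
Let $\kappa:\hB\times\hB\to\R$ be harmonic in each variable and let $\eta>0$. Then, for generic $M$, all disjoint $F,G\in\cB|M$ satisfy $|\kappa(F,G)-\kappa(\varnothing,\varnothing)|\leqslant\eta$.
\end{lemma}

\begin{proof}
At round $i$, Player I requires that, for all $s,t\in\hB$ contained in $\{m_1,\ldots,m_{i-1}\}$,
\begin{align*}
|\kappa(s\smallfrown m_i,t)-\kappa(s,t)|&\leqslant2^{-i}\eta\quad\text{if }s\notin\cB,\\
|\kappa(s,t\smallfrown m_i)-\kappa(s,t)|&\leqslant2^{-i}\eta\quad\text{if }t\notin\cB.
\end{align*}
These are finitely many conditions on $m_i$, and each defines a member of $\cU$. Let $F,G\in\cB|M$ be disjoint, and set $m_0=0$. When $i-1$ is replaced by $i$, at most one entry of the pair $(F\cap[1,m_{i-1}],G\cap[1,m_{i-1}])$ changes, so the value of $\kappa$ changes by at most $2^{-i}\eta$. It remains to sum over $i$.
\end{proof}

\subsection{Concentration in weakly compact sets}
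Let $Y$ be a Banach space and $C\geqslant1$. We say that $f:\cB\to Y$ is \emph{$C$-centered} if for every $\eta>0$ there is $y\in Y$ such that, for generic $M$,
\begin{equation}\label{centered}
\|f(F)-y\|\leqslant C\|f(F)-f(G)\|+\eta\quad\text{for all disjoint }F,G\in\cB|M.
\end{equation}

\begin{lemma}\label{centeredQ}
If $f:\cB\to Y$ is bounded and $C$-centered, then $\Delta(f)\leqslant2C\Lip_\sP(f)$ for every scheme $\sP$ with front $\cB$.
\end{lemma}

\begin{proof}
Fix $\eta>0$, and take $y$ and $M$ satisfying \eqref{centered}. Call $F\in\cB|M$ good if $\|f(F)-y\|\leqslant C\Lip_\sP(f)+\eta$. Every infinite subset of $M$ contains an interlaced pair, and hence a good set. By the theorem of Nash-Williams, there is an infinite $M'\subset M$ such that all members of $\cB|M'$ are good. So $\Delta(f)\leqslant2C\Lip_\sP(f)+2\eta$.
\end{proof}

For $\cB=[\N]^k$, the next lemma is essentially Kalton's argument from \cite{Kalton2007}. What matters for us is that it needs nothing about $F$ and $G$ except that they are disjoint.

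\begin{lemma}\label{harmonic}
If $h:\hB\to Y$ is harmonic for the weak topology, then its restriction to $\cB$ is $1$-centered.
\end{lemma}

\begin{proof}
Let $y=h(\varnothing)$. For $F\in\cB$, choose $g(F)\in B_{Y^*}$ with $\langle g(F),h(F)-y\rangle=\|h(F)-y\|$, and extend $g$ to a weak$^*$ harmonic map from $\hB$ into $B_{Y^*}$. The function $\kappa(s,t)=\langle g(s),h(t)-y\rangle$ is harmonic in each variable, and $\kappa(\varnothing,\varnothing)=0$. Since
\[
\|h(F)-y\|=\langle g(F),h(F)-h(G)\rangle+\kappa(F,G),
\]
the conclusion follows from Lemma \ref{kernel}.
\end{proof}

A map with values in a weakly compact set has a weakly harmonic extension. So the last two lemmas give the following.

\begin{corollary}\label{reflexive}
Let $\sP=(\cB,\mu)$ be a scheme. If $f:\cB\to Y$ has relatively weakly compact range, then $\Delta(f)\leqslant2\Lip_\sP(f)$. In particular, reflexive spaces have $\cQ_{\omega_1}$.
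\end{corollary}

\subsection{Repeated averages}
A non-empty family $\cA$ of finite subsets of $\N$ is \emph{hereditary} if it contains all subsets of its members. It is then a tree for the initial segment order. It is \emph{well-founded} if no infinite set has all its finite initial segments in $\cA$, and in that case its \emph{rank} is the usual ordinal rank of this tree.

The next statement is a version of Pt\'ak's lemma \cite{Ptak} in which each weight is chosen without knowledge of the later integers. The construction follows the repeated averages hierarchy of Argyros, Mercourakis and Tsarpalias \cite{AMT}.

\begin{lemma}\label{ptak}
Let $\cA$ be hereditary and well-founded, and let $\eta>0$. There is a scheme $(\cB,\mu)$ such that $\PP_F(A)\leqslant\eta$ for all $F\in\cB$ and $A\in\cA$.
\end{lemma}

\begin{proof}
We argue by induction on the rank of $\cA$, for all $\eta$ at once. If $\cA=\{\varnothing\}$, any scheme will do. Otherwise, for $m\in\N$, let
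\[
\cA_m=\{\varnothing\}\cup\bigcup_{a\leqslant m}\bigl\{A:\{a\}<A,\ \{a\}\cup A\in\cA\bigr\}.
\]
This family is hereditary. The rank of a finite union of well-founded trees is the maximum of their ranks, so $\cA_m$ has smaller rank than $\cA$. Let $(\cB_m,\mu_m)$ be a scheme given by the induction hypothesis for $\cA_m$ and $\eta/2$.

Fix an integer $N\geqslant2/\eta$. Let $\cB$ consist of the sets $F=F_1\cup\cdots\cup F_N$, where $F_1<\cdots<F_N$, the set $F_1$ is a singleton, and $F_l\in\cB_{\max F_{l-1}}$ for $2\leqslant l\leqslant N$. Reading an infinite set from left to right determines $F_1,\ldots,F_N$ uniquely, so $\cB$ is a front. Put
\[
\PP_F=\frac1N\sum_{l=1}^N\PP_{F_l},
\]
where $\PP_{F_1}$ is the Dirac mass and, for $l\geqslant2$, $\PP_{F_l}$ comes from the scheme with index $\max F_{l-1}$. The weight of $n\in F$ is positive and depends only on $F\cap[1,n]$, so we have defined a scheme.

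Let $A\in\cA$ and $F\in\cB$. We may assume that $\varnothing\neq A\subset F$. If $\min A\in F_i$, then $A\cap F_l\in\cA_{\max F_{l-1}}$ for all $l>i$, because $\cA$ is hereditary. Therefore $\PP_F(A)\leqslant\frac1N+\frac\eta2\leqslant\eta$.
\end{proof}

\section{Weak sequential completeness}\label{wsc}

The following proposition is the main step towards Theorems \ref{A} and \ref{B}.

\begin{proposition}\label{close}
Let $(x_n)$ be a bounded sequence in a Banach space $X$ and let $\eps>\osc(x_n)$. There is a scheme $\sP=(\cB,\mu)$ such that the map
\[
f(F)=\sum_{n\in F}\PP_F(n)x_n,\qquad F\in\cB,
\]
satisfies $\Lip_\sP(f)\leqslant\eps$.
\end{proposition}

\begin{proof}
Let $R=\sup_n\|x_n\|$. Choose $\delta>\osc(x_n)$ and $\eta>0$ with $\delta+4R\eta\leqslant\eps$. We record the oscillations of $(x_n)$ in a tree, in the spirit of \cite{KL}. Let $\cA$ consist of $\varnothing$ and of all sets $\{a_1<\cdots<a_k\}$ for which some $x^*\in B_{X^*}$ satisfies
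\begin{equation}\label{oscillation}
\max_{a_i<b\leqslant a_{i+1}}|x^*(x_{a_i}-x_b)|\geqslant\delta
\end{equation}
for all $i<k$. This family is hereditary. Suppose that all finite initial segments of an infinite set $\{a_1<a_2<\cdots\}$ belong to $\cA$. Each condition \eqref{oscillation} is weak$^*$ closed, so by compactness a single $x^*\in B_{X^*}$ satisfies all of them. This contradicts $\delta>\osc(x_n)$. Thus $\cA$ is well-founded, and we let $\sP$ be the scheme given by Lemma \ref{ptak} for $\cA$ and $\eta$.

For $F\in\cB$ and $r\in(0,1]$, let $F(r)$ be the unique $n\in F$ such that
\[
\mu(F\cap[1,n))<r\leqslant\mu(F\cap[1,n]).
\]
The law of $r\mapsto F(r)$ under Lebesgue measure is $\PP_F$. So, for an interlaced pair $(F,G)$,
\begin{equation}\label{coupling}
f(F)-f(G)=\int_0^1(x_{F(r)}-x_{G(r)})\,dr.
\end{equation}
Note that $F(r)\neq G(r)$, since $F$ and $G$ are disjoint. We claim that
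\begin{equation}\label{gap}
F(r)<G(r)\quad\Longrightarrow\quad F\cap\bigl(F(r),G(r)\bigr]=\varnothing.
\end{equation}
Indeed, once $F(r)$ has been dealt, the first set has mass at least $r$, while the second has mass less than $r$ until it receives $G(r)$. All the integers dealt in the meantime therefore go to the second set. The same argument gives \eqref{gap} with $F$ and $G$ exchanged.

Now fix $x^*\in B_{X^*}$, and let
\begin{align*}
E&=\{r\in(0,1]:|x^*(x_{F(r)}-x_{G(r)})|\geqslant\delta\},\\
A&=\{F(r):r\in E,\ F(r)<G(r)\},\\
A'&=\{G(r):r\in E,\ G(r)<F(r)\}.
\end{align*}
Let $a<a'$ be consecutive elements of $A$. Write $a=F(r)$, with $r\in E$ and $a<b=G(r)$. Then $|x^*(x_a-x_b)|\geqslant\delta$, and $b<a'$ by \eqref{gap}. So $x^*$ witnesses that $A\in\cA$. Similarly, $A'\in\cA$. The measure of $E$ is therefore at most $\PP_F(A)+\PP_G(A')\leqslant2\eta$, and \eqref{coupling} yields
\[
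|x^*(f(F)-f(G))|\leqslant\delta+4R\eta\leqslant\eps.\qedhere
\]
\end{proof}

We combine this with a classical extraction of James \cite{James}.

\begin{corollary}\label{test}
Let $(x_n)$ be a bounded sequence in $X$, with a weak$^*$ cluster point $x^{**}\in X^{**}$. Let $0<d<\dist(x^{**},X)$ and $\eps>\osc(x_n)$. Then there are a scheme $\sP=(\cB,\mu)$ and a map $f$ from $\cB$ into the convex hull of $\{x_n:n\in\N\}$ such that $\Lip_\sP(f)\leqslant\eps$ and
\[
\|f(F)-f(F')\|\geqslant d\qquad\text{whenever }F<F'\text{ in }\cB.
\]
\end{corollary}

\begin{proof}
We choose $x_i^*\in B_{X^*}$ and $n_1<n_2<\cdots$ recursively. At step $i$, let $H$ be the span of $\{x_{n_l}:l<i\}$. The norm of $x^{**}$ on $H^\perp$ is $\dist(x^{**},H)>d$, so there is $x_i^*\in B_{X^*}\cap H^\perp$ with $x^{**}(x_i^*)>d$. Since $x^{**}$ is a cluster point, we can then choose $n_i$, as large as we wish, with $x_l^*(x_{n_i})>d$ for all $l\leqslant i$.

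Passing to a subsequence does not increase $\osc$, so we may apply Proposition \ref{close} to $(x_{n_i})_i$. If $F<F'$ and $i=\min F'$, then $x_i^*(f(F))=0$ and $x_i^*(f(F'))>d$.
\end{proof}

\begin{theorem}\label{quantitative}
Assume that $X$ has $\cQ(\sP,C)$ for every scheme $\sP$. Then $\dist(x^{**},X)\leqslant C\osc(x_n)$ for every bounded sequence $(x_n)$ in $X$ and every weak$^*$ cluster point $x^{**}$ of $(x_n)$. In particular, $X$ is weakly sequentially complete.
\end{theorem}

\begin{proof}
We may assume that $x^{**}\notin X$. Let $d$, $\eps$ and $f$ be as in Corollary \ref{test}. Every $\cB|M$ contains two sets $F<F'$, so $d\leqslant\Delta(f)\leqslant C\eps$. This proves the inequality. A weakly Cauchy sequence is bounded and satisfies $\osc(x_n)=0$, so its weak$^*$ limit belongs to $X$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B}]
Under either assumption of Theorem \ref{A}, the space $X$ has $\cQ_{\omega_1}$ by Corollary \ref{reflexive} and Proposition \ref{invariance}. So Theorem \ref{quantitative} applies, and Theorem \ref{A} follows.

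In Theorem \ref{B}, (i) trivially implies (ii) and (iii), and we have just seen that each of these implies (iv). If $X$ does not contain $\ell_1$, every bounded sequence in $X$ has a weakly Cauchy subsequence, by Rosenthal's theorem \cite{Rosenthal}. Under (iv), this subsequence converges weakly by Theorem \ref{quantitative}. Hence $X$ is reflexive by the Eberlein--\v Smulian theorem.
\end{proof}

The argument only uses convex combinations, so it also applies to convex sets.

\begin{corollary}
Let $D$ be a closed, bounded, convex subset of a Banach space. Assume that $D$ uniformly embeds into a weakly compact subset of a Banach space, both sets being equipped with the norm metric. Then either $D$ is weakly compact, or $D$ contains a sequence equivalent to the unit vector basis of $\ell_1$.
\end{corollary}

\begin{proof}
Let $\phi$ be the embedding. If both conclusions fail, the theorems of Rosenthal and Eberlein--\v Smulian provide a weakly Cauchy sequence in $D$ with no weak limit. Apply Corollary \ref{test} to this sequence, and Corollary \ref{reflexive} to $\phi\circ f$. We get $d>0$ such that $\rho_\phi(d)\leqslant2\omega_\phi(\eps)$ for all $\eps>0$, which is impossible.
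\end{proof}

\begin{remark}
Every stable metric space embeds coarsely and uniformly into a reflexive space \cite{Kalton2007}. So Theorem \ref{A} remains true for embeddings into stable metric spaces.
\end{remark}

\section{Non-sufficiency of property $\cQ$}\label{optimal}

Theorem \ref{C} is the case $\sP_j=\mathsf K_j$ of the following result.

\begin{theorem}\label{countable}
Let $\sP_j=(\cB_j,\mu_j)$, $j\in\N$, be schemes. There are separable Banach spaces $X$ and $V$ which have $\cQ(\sP_j,20)$ for all $j$, and such that:
\begin{enumerate}[(i)]
\item $\dim X^{**}/X=1$ and $V$ has the Schur property;
\item neither $X$ nor $V$ coarsely embeds into a reflexive space, and neither $B_X$ nor $B_V$ uniformly embeds into a reflexive space.
\end{enumerate}
\end{theorem}

\subsection{The model space}
We begin with a James-type space modelled on the fronts $\cB_j$ (compare \cite{BHO}), to which we then apply interpolation.

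Call a function $\varphi=\sum_{i=1}^k\eps_i1_{I_i}$ on $\N$ \emph{admissible} if $\eps_i=\pm1$, the sets $I_1<\cdots<I_k$ are finite intervals, and there are $j\in\N$ and $F=\{n_1<\cdots<n_k\}\in\cB_j$ such that $j\leqslant n_1$ and $n_i\in I_i$ for all $i$. Let $K$ be the closure in $\{-1,0,1\}^\N$ of the set of all products $1_I\varphi$, where $\varphi$ is admissible and $I$ is a finite interval. Taking $I_1=[1,n_1]$ with $n_1$ large, we see that $K$ contains the indicator of every interval, finite or not.

\begin{lemma}\label{constant}
Every element of $K$ is eventually constant.
\end{lemma}

\begin{proof}
A pointwise limit of indicators of intervals is eventually constant. So, by compactness, it suffices to consider the limit $\varphi$ of a sequence of admissible functions $\varphi_r$, with witnesses $j_r$ and $F_r$. We may assume that $1_{F_r}$ converges pointwise to $1_F$ for some $F\subset\N$.

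The set $F$ is finite. Indeed, if $F\neq\varnothing$, then $j_r\leqslant\min F$ for large $r$, and we may assume that $j_r=j$ is constant. All finite initial segments of $F$ then lie in the well-founded tree $\widehat{\cB_j}$.

Fix $N$. For large $r$, the set $F_r\cap[1,N]$ has at most $|F|$ elements, so at most $|F|+1$ of the intervals defining $\varphi_r$ meet $[1,N]$. Hence $\varphi$ changes its value at most $2|F|+2$ times on $[1,N]$, and this bound does not depend on $N$.
\end{proof}

Let $Z$ be the completion of $c_{00}$ under the norm
\[
\|z\|_Z=\max_{\varphi\in K}\Bigl|\sum_n\varphi(n)z(n)\Bigr|.
\]
The unit vectors $(u_n)$ form a normalized bimonotone basis of $Z$. We write $Iz$ for the restriction of $z$ to an interval $I$, and we regard the elements of $K$ as members of $B_{Z^*}$. One of them is the summing functional $S=1_\N$. The space $Z$ is isometric to a subspace of $C(K)$. By Lemma \ref{constant} and dominated convergence, $(u_n)$ converges weak$^*$ to some $e_0\in Z^{**}$. This limit vanishes on the coordinate functionals and $e_0(S)=1$, so $e_0\notin Z$.

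Let $W$ be the absolutely convex hull of $\{u_n:n\in\N\}$, and let $|\cdot|_l$ be the gauge of $2^lW+2^{-l}B_Z$. We define
\[
X=\Bigl\{z\in Z:\|z\|=\Bigl(\sum_{l=1}^\infty|z|_l^2\Bigr)^{1/2}<\infty\Bigr\},
\]
and we denote by $J:X\to Z$ the inclusion. By \cite[Lemma 1]{DFJP}, $X$ is a Banach space, $W\subset B_X$, the map $J^{**}$ is injective, and $(J^{**})^{-1}(Z)=X$. Moreover, $\|z\|_Z\leqslant3|z|_1\leqslant3\|z\|$. The space $X$ is separable, being a subspace of an $\ell_2$-sum of renormings of $Z$.

\begin{lemma}\label{quasi}
The sequence $(u_n)$ converges weak$^*$ in $X^{**}$ to an element $e\notin X$, and $X^{**}=X\oplus\R e$.
\end{lemma}

\begin{proof}
The injective map $J^{**}$ sends every weak$^*$ cluster point of $(u_n)$ to $e_0$. So there is only one such point $e$, and $e\notin X$. The set
\[
W'=\Bigl\{ae_0+\sum_na_nu_n:|a|+\sum_n|a_n|\leqslant1\Bigr\}\subset Z+\R e_0
\]
is weak$^*$ compact, since it is the image of $B_{c^*}$ under the adjoint of the operator $z^*\mapsto(z^*(u_n))_n$ from $Z^*$ to $c$. By Goldstine's theorem, $J^{**}(B_{X^{**}})\subset2^lW'+2^{-l}B_{Z^{**}}$ for all $l$. As $Z+\R e_0$ is norm closed, it contains $J^{**}(X^{**})$. Thus, for each $x^{**}\in X^{**}$, there is $a\in\R$ with $J^{**}(x^{**}-ae)\in Z$, and then $x^{**}-ae\in X$.
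\end{proof}

\subsection{Concentration in the model space}
A bounded map into $X$ need not have a weakly harmonic extension. We show, by a gliding hump argument, that on the fronts $\cB_j$ the defect is controlled by the admissible functions.

\begin{proposition}\label{model}
For every $j\in\N$, every bounded map $f:\cB_j\to X$ is $10$-centered.
\end{proposition}

\begin{proof}
Write $\cB=\cB_j$ and fix $\eta>0$. Let $H=\ker e\subset X^*$. By Lemma \ref{quasi}, the canonical map from $X$ to $H^*=X^{**}/\R e$ is an isomorphism. So $f$ has a bounded extension $f:\hB\to X$ which is harmonic for $\sigma(X,H)$. For $s\in\hB\setminus\cB$, put $d(s,n)=f(s\smallfrown n)-f(s)$. The weak$^*$ limit of $d(s,n)$ along $\cU$, taken in $X^{**}$, vanishes on $H$. It is thus equal to $a(s)e$ for some $a(s)\in\R$. In particular, along $\cU$, the vectors $d(s,n)$ tend to $0$ coordinatewise and $S(d(s,n))$ tends to $a(s)$.

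For $t\in\hB$, let
\[
v(t)=\sum_{n\in t}a(t\cap[1,n))\,u_n,\qquad \alpha(t)=\sum_{n\in t}|a(t\cap[1,n))|.
\]
Then $\|v(t)\|\leqslant\alpha(t)$. The map $h=f-v$ is weakly harmonic, because
\[
h(s\smallfrown n)-h(s)=d(s,n)-a(s)u_n.
\]
Lemma \ref{harmonic}, which does not require $h$ to be bounded, gives $y\in X$ such that, for generic $M$ and all disjoint $F,G\in\cB|M$,
\begin{equation}\label{first}
\|f(F)-y\|\leqslant\|f(F)-f(G)\|+2\alpha(F)+\alpha(G)+\eta.
\end{equation}

To estimate $\alpha$, we describe a second strategy for Player I, who keeps track of auxiliary integers $0=q_0<q_1<\cdots$ and of the intervals $I_i=(q_{i-1},q_i]$. The aim is that $m_1\geqslant j$, that $m_i\in I_i$, and that
\begin{equation}\label{hump}
\|d(s,m_i)-I_id(s,m_i)\|_Z\leqslant2^{-i}\eta,\qquad|S(d(s,m_i))-a(s)|\leqslant2^{-i}\eta
\end{equation}
for the finitely many $s\in\hB\setminus\cB$ contained in $\{m_1,\ldots,m_{i-1}\}$. At round $i$, Player I requires that $m_i>\max\{j,q_{i-1}\}$, that the second inequality in \eqref{hump} hold, and that $\|[1,q_{i-1}]d(s,m_i)\|_Z\leqslant2^{-i-1}\eta$ for all these $s$. Once $m_i$ is known, a sufficiently large $q_i\geqslant m_i$ ensures the first inequality, since $(u_n)$ is a basis of $Z$.

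Let $M$ be an outcome of this strategy and let $F,G\in\cB|M$ be disjoint. Put $s_i=F\cap[1,m_i)$ if $m_i\in F$, and $s_i=G\cap[1,m_i)$ if $m_i\in G$. With $d_i=d(s_i,m_i)$, we have
\[
f(F)-f(G)=\sum_{m_i\in F}d_i-\sum_{m_i\in G}d_i.
\]
Choose signs with $\eps_ia(s_i)=|a(s_i)|$. The function $\varphi=\sum_{m_i\in F}\eps_i1_{I_i}$ is admissible. If $m_i\in F$, then $\varphi(I_id_i)=\eps_iS(I_id_i)$, so $\varphi(d_i)\geqslant|a(s_i)|-3\cdot2^{-i}\eta$ by \eqref{hump}. If $m_i\in G$, then $\varphi(I_id_i)=0$, so $|\varphi(d_i)|\leqslant2^{-i}\eta$. Hence
\[
\alpha(F)\leqslant\|f(F)-f(G)\|_Z+3\eta\leqslant3\|f(F)-f(G)\|+3\eta.
\]
The same bound holds for $\alpha(G)$. Together with \eqref{first}, this shows that, for generic $M$ and all disjoint $F,G\in\cB|M$,
\[
\|f(F)-y\|\leqslant10\|f(F)-f(G)\|+10\eta.\qedhere
\]
\end{proof}

For the Schur space, we need to pass to $\ell_1$-sums.

\begin{lemma}\label{sum}
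Let $\cB$ be a front, $Y$ a Banach space and $C\geqslant1$. If every bounded map from $\cB$ into $Y$ is $C$-centered, then so is every bounded map from $\cB$ into $\ell_1(Y)$.
\end{lemma}

\begin{proof}
Let $f=(f_i)_i:\cB\to\ell_1(Y)$ be bounded and let $\eta>0$. The map $w(F)=(\|f_i(F)\|^{1/2})_i$ is bounded in $\ell_2$, so it has a weakly harmonic extension to $\hB$. Choose $N$ with $\sum_{i>N}w_i(\varnothing)^2\leqslant\eta$, and let $\kappa(s,t)=\sum_{i>N}w_i(s)w_i(t)$. This function is harmonic in each variable. For all $F,G\in\cB$,
\[
\|f_i(F)\|-\|f_i(F)-f_i(G)\|\leqslant\min\{\|f_i(F)\|,\|f_i(G)\|\}\leqslant w_i(F)w_i(G).
\]
So, by Lemma \ref{kernel}, for generic $M$ and all disjoint $F,G\in\cB|M$,
\[
\sum_{i>N}\|f_i(F)\|\leqslant\sum_{i>N}\|f_i(F)-f_i(G)\|+2\eta.
\]
For $i\leqslant N$, choose $y_i\in Y$ for which $f_i$ satisfies \eqref{centered} with $\eta/N$ in place of $\eta$. Adding these inequalities, we see that $f$ and $y=(y_1,\ldots,y_N,0,\ldots)$ satisfy \eqref{centered} for generic $M$, with $3\eta$ in place of $\eta$.
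\end{proof}

\begin{proof}[Proof of Theorem \ref{countable}]
By Proposition \ref{model} and Lemmas \ref{sum} and \ref{centeredQ}, the space $\ell_1(X)$ has $\cQ(\sP_j,20)$ for all $j$. So do all its subspaces, and in particular $X$. By Lemma \ref{quasi}, $\dim X^{**}/X=1$ and $X$ is not weakly sequentially complete. Theorem \ref{A} then gives (ii) for $X$.

For $k\in\N$, let $V_k$ be $\ell_1$ with the equivalent norm
\[
\|a\|_{V_k}=\Bigl\|\sum_na_nu_n\Bigr\|_X+\frac1k\sum_n|a_n|,
\]
and let $V=(\sum_kV_k)_{\ell_1}$. As an $\ell_1$-sum of Schur spaces, $V$ has the Schur property. Each $V_k$ is isometric to a subspace of $X\oplus_1\ell_1$, so $V$ is isometric to a subspace of $\ell_1(X)$.

Fix $k$, let $(v_n)$ be the unit vector basis of $V_k\subset V$, and let $v^{**}$ be one of its weak$^*$ cluster points. Since $(u_n)$ is weakly Cauchy in $X$, we have $\osc(v_n)\leqslant2/k$. The functionals $a\mapsto\frac13\sum_{n\geqslant N}a_n$ on $V_k$, extended by $0$ on the other summands, belong to $B_{V^*}$. They tend to $0$ pointwise on $V$ as $N\to\infty$, while $v^{**}$ takes the value $\frac13$ on each of them. Hence $\dist(v^{**},V)\geqslant\frac13$. As $k$ is arbitrary, $V$ does not satisfy the inequality of Theorem \ref{A} with any constant. This gives (ii) for $V$.
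\end{proof}

\begin{remark}
We do not know whether every separable Banach space with $\cQ_{\omega_1}$ coarsely embeds into a reflexive space. By Theorem \ref{B}, a counterexample would have to contain $\ell_1$.
\end{remark}

\end{document}
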